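\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\pt{\partial}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Steklov eigenvalues on the two sides of a hypersurface]{Steklov eigenvalues on the two sides of a hypersurface and Laplacian eigenvalues on the hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Laplacian eigenvalues of a closed hypersurface in Euclidean space control the Steklov eigenvalues of its two sides, with no geometric hypothesis and no geometric constant. In particular, the product of the first interior and exterior Steklov eigenvalues is at most the first Laplacian eigenvalue, with equality for spheres. For mean convex domains we bound the interior spectrum alone. In a closed Riemannian manifold similar bounds hold, with an error depending only on the ambient manifold. As an application, we obtain a sharp Weinstock-type inequality for all surfaces of genus zero in $\R^3$. The main tools are a boundary identity for Dirac operators and the Cauchy transform.
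\end{abstract}

\section{Introduction}\label{sec1}

Let $M$ be either $\R^{n+1}$ or a closed connected Riemannian manifold of dimension $n+1\geq 2$. Let $\Omega\subset M$ be a bounded open set with smooth nonempty boundary $\Sigma$; neither is assumed connected. We write $\nu$ for the outward unit normal and $H$ for the sum of the principal curvatures, so that $H=n$ on the unit sphere. The two sides of $\Sigma$ are $\Omega^+=\Omega$ and $\Omega^-=M\setminus\overline\Omega$. Each carries a Steklov problem
\[
\begin{cases}
\Delta u=0,&\text{ in }\Omega^\pm,\\
\pm\dfrac{\pt u}{\pt\nu}=\sigma u,&\text{ on }\Sigma,
\end{cases}
\]
with spectrum
\[
0=\sigma_0^\pm\leq\sigma_1^\pm\leq\sigma_2^\pm\leq\cdots\nearrow\infty .
\]
On an unbounded side we require only a finite Dirichlet integral, so the constants are eigenfunctions there too. See \cite{CGGS} for a survey and \cite{AtE,BGGLP} for exterior problems. We also write $\sigma_j=\sigma_j^+$, and we denote by
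\[
0=\lambda_0\leq\lambda_1\leq\lambda_2\leq\cdots\nearrow\infty
\]
the spectrum of the Laplacian of $\Sigma$. For the unit sphere, the spherical harmonics of degree $l\geq1$ give the eigenvalues
\begin{equation}\label{sphere}
\sigma^+=l,\qquad \sigma^-=l+n-1,\qquad \lambda=l(l+n-1).
\end{equation}

Both $\sigma_j^+$ and $\sigma_j^-$ are asymptotic to $\sqrt{\lambda_j}$, and it is a basic question what survives of this relation for a fixed $j$. Provenzano and Stubbe \cite{PS} bounded $|\sigma_j-\sqrt{\lambda_j}|$ for Euclidean domains, by a method that goes back to H\"ormander (see \cite{GKLP}). Xiong \cite{Xi} treated convex domains in Riemannian manifolds, and Colbois, Girouard and Hassannezhad \cite{CGH} treated general manifolds with boundary. In these works even the upper bound for $\sigma_j$ involves the largest principal curvature or the rolling radius, so it degenerates when $\Omega$ becomes thin or $\Sigma$ becomes rough.

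In the plane the situation is much better. Weinstock \cite{We} ($k=1$) and Hersch, Payne and Schiffer \cite{HPS} proved for simply connected domains that
\begin{equation}\label{HPS}
\sigma_k\leq \frac{2\pi k}{|\Sigma|}=\sqrt{\lambda_{2k}}.
\end{equation}
No geometric constant appears here. Our purpose is to find inequalities of this kind in all dimensions. It turns out that they hold for every hypersurface, once both of its sides are taken into account.

For $c\in\R$ let $\tau_1(c)\leq\tau_2(c)\leq\cdots$ be the numbers
\[
\sigma_j^++c\quad(j\geq1)\qquad\text{and}\qquad\sigma_j^--c\quad(j\geq1),
\]
merged into one list with multiplicities. Put $\tau_j=\tau_j(0)$ and $x_+=\max\{x,0\}$. Our main result is the following.

\begin{thm}\label{thm1}
Let $\Omega\subset\R^{n+1}$ be any bounded open set with smooth boundary.
\begin{enumerate}
\item We have
\begin{equation}\label{prod}
\sigma_1^+\sigma_1^-\leq\lambda_1,
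\end{equation}
with equality for round spheres. More generally, with $N=1+n(n+1)/2$,
\begin{equation}\label{prodpq}
\sigma_p^+\sigma_q^-\leq\lambda_{N(p+q-2)+1},\qquad p,q\geq1.
\end{equation}
\item For every $c\in\R$ and $k\geq1$,
\begin{equation}\label{sum}
\sum_{j=1}^k\tau_j(c)_+^2\leq\sum_{j=1}^k(\lambda_j+c^2).
\end{equation}
Equality holds for the unit sphere when $c=(n-1)/2$ and $k\leq n+1$.
\item For every $k\geq1$,
\begin{equation}\label{ind}
\tau_k^2\leq\min\{n\lambda_k,\ 2\lambda_{2k-1}\}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}\label{remholes}
Remove $k$ disjoint closed balls from the interior of a ball. Then $\lambda_k=0$, while $\sigma_1^+>0$ and $\tau_{k+1}>0$. So in general one side cannot be bounded by itself, and $\tau_k$ cannot be replaced by $\tau_{k+1}$ in \eqref{ind}, whatever the constant.
\end{rem}

A lower bound on the mean curvature is enough to dispense with the exterior.

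\begin{thm}\label{thm2}
Let $\Omega\subset\R^{n+1}$ be as in Theorem \ref{thm1}, with $H\geq-b$ for some $b\geq0$. Then for every $k\geq1$,
\begin{equation}\label{mcsum}
\sum_{j=0}^{k-1}(\sigma_j-b)_+^2\leq\frac12\sum_{j=0}^{2k-1}\lambda_j,
\end{equation}
and
\begin{equation}\label{mcind}
\sigma_k\leq b+\min\Big\{\sqrt{n\lambda_{2k}},\ \sqrt{2\lambda_{4k-1}}\Big\}.
\end{equation}
\end{thm}

For mean convex domains $b=0$, and the bounds involve neither curvature, nor thickness, nor topology. For $n=1$ and $b=0$, \eqref{mcind} gives \eqref{HPS} for convex domains. In a Riemannian manifold the same method gives an error term which does not depend on the hypersurface.

\begin{thm}\label{thm3}
For every closed connected Riemannian manifold $M^{n+1}$ there is a constant $C_M$ such that the following holds for every open set $\Omega\subset M$ with smooth nonempty boundary, every $k\geq1$ and every $0<\eps\leq1$.
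\begin{enumerate}
\item Let $\hat\tau_0\leq\hat\tau_1\leq\cdots$ be the merged list of all $\sigma_j^+$ and $\sigma_j^-$, $j\geq0$. Then
\[
\Big(\frac1k\sum_{j=0}^{k-1}\hat\tau_j^2\Big)^{\frac12}\leq(1+\eps)\Big(\frac1k\sum_{j=0}^{k-1}\lambda_j\Big)^{\frac12}+\frac{C_M}{\eps}.
\]
\item If $H\geq-b$ with $b\geq0$, then
\[
\Big(\frac1k\sum_{j=0}^{k-1}\sigma_j^2\Big)^{\frac12}\leq(1+\eps)\bigg[\Big(\frac1{2k}\sum_{j=0}^{2k-1}\lambda_j\Big)^{\frac12}+b\bigg]+\frac{C_M}{\eps}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
Two other comparisons are close to ours. Wang and Xia \cite{WX} and Karpukhin \cite{Ka} bound $\sigma_k$ linearly in $\lambda_k$, under curvature assumptions that include a positive lower bound on the curvature of the boundary. Yang and Yu \cite{YY} extended the argument of \cite{HPS} to all dimensions; in their product inequality the second factor is a Steklov eigenvalue on differential forms. To our knowledge, for $n\geq2$ Theorem \ref{thm1} is the first comparison of scalar Steklov eigenvalues with the $\lambda_j$ that holds for all hypersurfaces and contains no geometric quantity.
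\end{rem}

\begin{rem}
We do not determine all cases of equality in \eqref{prod}. We also do not know whether the factor $n$ in \eqref{ind} and \eqref{mcind} can be removed, and the index in \eqref{prodpq} is probably not optimal for $p+q>2$.
\end{rem}

Weinstock's inequality extends to convex domains in higher dimensions \cite{BFNT}. However, Fraser and Schoen \cite{FS} showed that it fails for contractible domains, already in $\R^3$. Theorem \ref{thm1} restores a sharp inequality without convexity.

\begin{corr}\label{corr1}
Let $\Sigma\subset\R^3$ be a smooth closed connected embedded surface of genus $\gamma$. Then
\begin{equation}\label{wein}
\sigma_1^+\sigma_1^-\,|\Sigma|\leq8\pi\Big\lfloor\frac{\gamma+3}{2}\Big\rfloor .
\end{equation}
If $\gamma=0$, equality holds if and only if $\Sigma$ is a round sphere. Moreover, for $\gamma=0$ and every $k\geq1$ we have $\tau_k^2|\Sigma|\leq16\pi k$, and also $\sigma_k^2|\Sigma|\leq32\pi k$ if $H\geq0$.
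\end{corr}

The proofs in \cite{PS,Xi,CGH} use a Pohozaev identity with a vector field extending $\nu$, and the geometric constants come from the derivative of this field. We avoid any such extension by working with solutions of a Dirac equation, which play the role of the conjugate harmonic functions in \cite{HPS}. A section $\Phi$ on $\Sigma$ is the jump of two such solutions, one on each side. The sum of their energies is a boundary integral in which $\Phi$ is differentiated once and no curvature appears. We take for $\Phi$ the Laplacian eigenfunctions multiplied by the elements of a fixed frame, and count dimensions.

The ingredients are classical. The boundary identity is the Reilly-type formula used for spinors by Hijazi, Montiel and Zhang \cite{HMZ}. Our use of local boundary conditions follows Hijazi and Montiel \cite{HM}. The splitting of $\Phi$ is the Cauchy transform of Clifford analysis \cite{GM}. For scalar $\Phi$, its scalar part is the double layer potential, and the resulting energy identity is closely related to Maue's formula \cite{Ma}.

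Section \ref{sec2} collects the variational facts and the Dirac bundles that we need. Section \ref{sec3} contains the boundary identity and two extension results. The theorems and the corollary are proved in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

Throughout, $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and the inner product of $L^2(\Sigma)$. Inner products are linear in the first variable. Fix a real orthonormal basis $\{f_j\}_{j\geq0}$ of Laplacian eigenfunctions on $\Sigma$, with $f_0$ constant.

Let $\mathcal E^\pm$ be the space of $u\in H^1_{\rm loc}(\overline{\Omega^\pm})$ with $du\in L^2(\Omega^\pm)$. The least Dirichlet integral of an extension in $\mathcal E^\pm$ defines a closed quadratic form on $L^2(\Sigma)$ with domain $H^{1/2}(\Sigma)$. Its eigenvalues are the $\sigma_j^\pm$. Let $\{\varphi_j^\pm\}_{j\geq0}$ be a real orthonormal eigenbasis, with $\varphi_0^\pm$ constant. For complex-valued $u\in\mathcal E^\pm$ and $p\geq0$,
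\begin{equation}\label{var}
(u,\varphi_j^\pm)=0\ \text{ for }0\leq j<p\quad\Longrightarrow\quad\int_{\Omega^\pm}|du|^2\geq\sigma_p^\pm\|u\|^2 .
\end{equation}

A \emph{Dirac bundle} on $M$ is a Hermitian bundle $S$ with a metric connection $\nabla$ and a parallel, skew-Hermitian Clifford multiplication satisfying $X\cdot X\cdot\psi=-|X|^2\psi$. Its Dirac operator $D=\sum e_i\cdot\nabla_{e_i}$ satisfies
\[
D^2=\nabla^*\nabla+\mathcal R,
\]
where $\mathcal R$ is a Hermitian endomorphism; see \cite[Chapter II]{LM}. We need a Dirac bundle with a global orthonormal frame $s_1,\dots,s_r$. A section $\psi$ then has $r$ complex \emph{components}, and $d\psi$ denotes its componentwise differential.

\smallskip
\noindent\emph{The Euclidean case.} Let $S$ be the trivial bundle whose fibre is the complexified Clifford algebra of $\R^{n+1}$, with left multiplication and $\nabla=d$. The frame consists of the $r=2^{n+1}$ ordered products of standard basis vectors. Here $\mathcal R=0$ and $D^2=-\Delta$. We set $m=0$.

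\smallskip
\noindent\emph{The closed case.} We set $m=1$ and use the following lemma, which needs no spin structure.

\begin{lem}\label{lemtriv}
Every closed connected Riemannian manifold has a Dirac bundle of positive rank which is trivial as a vector bundle.
\end{lem}

\begin{proof}
We use two standard facts on complex $K$-theory \cite{At,Hu}. First, classes of rank zero in $K(M)$ are nilpotent. Second, a class of rank at least $\dim M$ is represented by a vector bundle, which is unique up to isomorphism.

The complexified Clifford bundle $S_0$ of $M$ is a Dirac bundle. Write $[S_0]=r_0+\eta$, where $r_0$ is the rank and $\eta^q=0$. The class
\[
\xi=(n+1)\sum_{i=0}^{q-1}r_0^{q-1-i}(-\eta)^i
\]
has rank at least $n+1$, so $\xi=[E]$ for a bundle $E$. Since $[S_0]\xi=(n+1)r_0^q$, the bundle $S_0\otimes E$ is trivial. It is a Dirac bundle for any Hermitian metric and metric connection on $E$.
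\end{proof}

Fix such a bundle and an orthonormal frame once and for all. There is a constant $K$, independent of $\Omega$, such that
\begin{equation}\label{K}
|\nabla\psi-d\psi|\leq K|\psi|,\qquad\mathcal R\geq-K .
\end{equation}
In the Euclidean case we take $K=0$.

Finally we record the dimension count that replaces the min-max principle.

\begin{lem}\label{lemcount}
Let $V$ be a finite-dimensional space of smooth sections of $S|_\Sigma$, and let $A:V\to L^2(\Sigma,S)$ be linear, with singular values $t_0\leq t_1\leq\cdots$.
\begin{enumerate}
\item Any $\ell<\dim V$ linear functionals on $V$ vanish simultaneously on some $\Phi\neq0$ with $\|A\Phi\|\leq t_\ell\|\Phi\|$.
\item If $\dim V=\rho k$ and $\{\Phi_\alpha\}$ is an orthonormal basis of $V$, then
\[
\rho\sum_{j=0}^{k-1}t_{\rho j}^2\leq\sum_\alpha\|A\Phi_\alpha\|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose $\Phi$ in the span of the first $\ell+1$ eigenvectors of $A^*A$. In (2) the right side is $\operatorname{tr}A^*A=\sum_it_i^2$, and the $t_i$ are nondecreasing.
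\end{proof}

\section{A boundary identity and its consequences}\label{sec3}

For a section $\Phi$ of $S|_\Sigma$ define
\[
T\Phi=\sum_{i=1}^n\nu\cdot e_i\cdot\nabla_{e_i}\Phi,
\]
where $e_1,\dots,e_n$ is an orthonormal frame of $T\Sigma$. The operator $T$ changes sign when $\nu$ is reversed. For a section $\psi$ on one side $U$ of $\Sigma$, put
\[
Q(\psi)=\int_U\Big(|\nabla\psi|^2+\la\mathcal R\psi,\psi\ra-|D\psi|^2\Big).
\]

\begin{lem}\label{lemid}
The operator $T$ is symmetric, and $T+H/2$ anticommutes with Clifford multiplication by $\nu$. If $\psi\in H^1(\Omega,S)$, then
\begin{equation}\label{id}
Q(\psi)=(T\psi,\psi),
\end{equation}
where the right side is the pairing of $H^{-1/2}(\Sigma)$ with $H^{1/2}(\Sigma)$. If moreover $D\psi=i\mu\psi$ with $\mu\in\R$, then
\begin{equation}\label{mass}
-2\mu\int_\Omega|\psi|^2=(i\nu\cdot\psi,\psi).
\end{equation}
\end{lem}

\begin{proof}
By density it suffices to consider smooth sections in the integral formulas. The divergence theorem gives
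\begin{equation}\label{green}
\int_\Omega\big(\la D\psi,\chi\ra-\la\psi,D\chi\ra\big)=(\nu\cdot\psi,\chi),
\end{equation}
and $\chi=\psi$ yields \eqref{mass}. Now integrate $\la D^2\psi,\chi\ra=\la\nabla^*\nabla\psi+\mathcal R\psi,\chi\ra$ by parts. Since $\nabla_\nu\psi+\nu\cdot D\psi=T\psi$, we obtain
\[
\int_\Omega\Big(\la\nabla\psi,\nabla\chi\ra+\la\mathcal R\psi,\chi\ra-\la D\psi,D\chi\ra\Big)=(T\psi,\chi).
\]
This proves \eqref{id}. The left side is a Hermitian form, so $T$ is symmetric. Finally $\sum e_i\cdot\nabla_{e_i}\nu=-H$ and $\nu\cdot e_i\cdot\nu=e_i$ in the Clifford algebra. Hence
\[
T(\nu\cdot\Phi)=-H\nu\cdot\Phi+\sum_{i=1}^ne_i\cdot\nabla_{e_i}\Phi=-H\nu\cdot\Phi-\nu\cdot T\Phi ,
\]
which is the anticommutation.
\end{proof}

The next proposition is the key estimate. It requires nothing of the geometry of $\Sigma$.

\begin{prop}\label{prop1}
There is a linear map $\Phi\mapsto(\psi^+,\psi^-)$, from smooth sections of $S|_\Sigma$ to pairs of sections with components in $\mathcal E^\pm$, such that
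\[
D\psi^\pm=im\psi^\pm\ \text{ in }\Omega^\pm,\qquad\psi^+-\psi^-=\Phi\ \text{ on }\Sigma ,
\]
and such that for $\Phi\neq0$ and all $c\in\R$,
\begin{equation}\label{key}
Q(\psi^+)+Q(\psi^-)+c\big(\|\psi^+\|^2-\|\psi^-\|^2\big)\leq\frac{\|(T+c)\Phi\|}{\|\Phi\|}\big(\|\psi^+\|^2+\|\psi^-\|^2\big).
\end{equation}
In the Euclidean case the map has two further properties.
\begin{enumerate}
\item If $\Phi$ has mean zero on $\Sigma$, then so have $\psi^+$ and $\psi^-$.
\item If $\Phi$ is scalar, then $\psi^\pm$ take values in the $N$-dimensional space spanned by the scalars and the bivectors.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde\Phi$ be the componentwise harmonic extension of $\Phi$ to $\Omega$. Let $F$ be equal to $(D-im)\tilde\Phi$ in $\Omega$ and to $0$ elsewhere. We solve $(D-im)\chi=F$ on $M$ as follows. In the closed case $D$ is elliptic and self-adjoint, so $D-i$ is an isomorphism from $H^1$ to $L^2$. In the Euclidean case we put $\chi=D(\Gamma*F)$, where $\Gamma$ is the fundamental solution of $-\Delta$. Then $\chi\in H^1_{\rm loc}$, and at infinity $\chi=O(|x|^{-n})$ and $d\chi=O(|x|^{-n-1})$.

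Set $\psi^+=\tilde\Phi-\chi$ in $\Omega^+$ and $\psi^-=-\chi$ in $\Omega^-$. These satisfy the equation and the jump condition. Applying \eqref{id} on each side gives
\begin{equation}\label{two}
Q(\psi^+)=(T\psi^+,\psi^+),\qquad Q(\psi^-)=-(T\psi^-,\psi^-).
\end{equation}
For the unbounded side we apply \eqref{id} to $\Omega^-\cap B_R$. The term on $\pt B_R$ is $O(R^{-n-1})$ and vanishes in the limit.

In the Euclidean case we now subtract from both $\psi^+$ and $\psi^-$ the mean of $\psi^+$ over $\Sigma$. This preserves the equation and the jump. It also preserves \eqref{two}, because $T$ is symmetric and annihilates constants. Property (1) follows. If $\Phi$ is scalar, then $F$ is vector-valued, so $\chi$ is a sum of products of two vectors. This gives (2).

By \eqref{two} and the symmetry of $T$, the left side of \eqref{key} equals
\[
\big((T+c)\psi^+,\psi^+\big)-\big((T+c)\psi^-,\psi^-\big)=\re\big((T+c)\Phi,\ \psi^++\psi^-\big).
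\]
Now \eqref{key} follows from the Cauchy--Schwarz inequality together with
\[
\|\Phi\|\,\|\psi^++\psi^-\|\leq\tfrac12\big(\|\psi^+-\psi^-\|^2+\|\psi^++\psi^-\|^2\big)=\|\psi^+\|^2+\|\psi^-\|^2 .\qedhere
\]
\end{proof}

When $H$ is bounded below, the exterior solution can be replaced by a second interior one.

\begin{prop}\label{prop2}
Assume $H\geq-b$ with $b\geq0$. There is a linear map $\Phi\mapsto(\psi,\psi')$ to pairs of smooth sections on $\overline\Omega$ such that $D\psi=-im\psi$ and $D\psi'=im\psi'$. For $\Phi\neq0$ it satisfies $\|\psi\|^2+\|\psi'\|^2>0$ and
\begin{equation}\label{key2}
Q(\psi)+Q(\psi')\leq\Big(\frac{\|T\Phi\|}{\|\Phi\|}+b\Big)\big(\|\psi\|^2+\|\psi'\|^2\big).
\end{equation}
\end{prop}

\begin{proof}
Let $P^\pm=\frac12(1\pm i\nu\cdot)$. These are complementary orthogonal projections of $S|_\Sigma$. Consider the problems
\[
\begin{cases}(D+im)\psi=0,&\text{ in }\Omega,\\ P^+\psi=P^+\Phi,&\text{ on }\Sigma,\end{cases}
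\qquad
\begin{cases}(D-im)\psi'=0,&\text{ in }\Omega,\\ P^-\psi'=P^-\Phi,&\text{ on }\Sigma.\end{cases}
\]
For $0\neq\xi\in T\Sigma$, multiplication by $\nu\cdot\xi$ interchanges the ranges of $P^+$ and $P^-$. Therefore both problems are elliptic, hence Fredholm with smooth solutions \cite{BB}. By \eqref{green}, the homogeneous boundary conditions make them adjoint to each other.

Suppose $\Phi=0$. Then \eqref{mass} gives $2m\int_\Omega|\psi|^2+\|P^-\psi\|^2=0$. In the closed case this forces $\psi=0$. In the Euclidean case $\psi$ is harmonic and vanishes on $\Sigma$, so again $\psi=0$. In the same way $\psi'=0$. Hence both problems are uniquely solvable for every $\Phi$.

Put $\Psi=P^-\psi+P^+\psi'$ on $\Sigma$. Then
\[
\psi=P^+\Phi+P^-\Psi,\qquad\psi'=P^-\Phi+P^+\Psi,\qquad|\psi|^2+|\psi'|^2=|\Phi|^2+|\Psi|^2 .
\]
By Lemma \ref{lemid}, the symmetric operator $\mathcal D=T+H/2$ interchanges the ranges of $P^\pm$. Thus $(\mathcal D\psi,\psi)+(\mathcal D\psi',\psi')=2\re(\mathcal D\Phi,\Psi)$, and \eqref{id} gives
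\begin{align*}
Q(\psi)+Q(\psi')&=2\re(\mathcal D\Phi,\Psi)-\frac12\int_\Sigma H\big(|\Phi|^2+|\Psi|^2\big)\\
&=2\re(T\Phi,\Psi)-\frac12\int_\Sigma H\,|\Phi-\Psi|^2\\
&\leq\Big(\frac{\|T\Phi\|}{\|\Phi\|}+b\Big)\big(\|\Phi\|^2+\|\Psi\|^2\big).\qedhere
\end{align*}
\end{proof}

It remains to relate $Q$ and $T$ to scalar quantities.

\begin{lem}\label{lemscalar}
In the Euclidean case the following hold.
\begin{enumerate}
\item If $D\psi=0$ on a side $U$, then $Q(\psi)=\int_U|d\psi|^2$.
\item For a function $f$ on $\Sigma$, an element $s_a$ of the frame and $c\in\R$,
\[
\|(T+c)(fs_a)\|^2=\|df\|^2+c^2\|f\|^2 .
\]
\item Every section $\Phi$ on $\Sigma$ satisfies $\|T\Phi\|^2\leq n\|d\Phi\|^2$.
\end{enumerate}
In the closed case the following hold.
\begin{enumerate}\setcounter{enumi}{3}
\item If $D\psi=\pm i\psi$ on a side $U$, and $0<\eps\leq1$, then
\[
\int_U|d\psi|^2\leq(1+\eps)Q(\psi)+\frac{1+K+K^2}{\eps}\|\psi\|^2 .
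\]
\item For a function $f$ on $\Sigma$, $\|T(fs_a)\|\leq\|df\|+\sqrt n\,K\|f\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) is the definition of $Q$. For (2), note that $1,\nu\cdot e_1,\dots,\nu\cdot e_n$ are orthonormal in the Clifford algebra, and that right multiplication by $s_a$ is an isometry. Statement (3) is the Cauchy--Schwarz inequality.

For (4), put $I=\int_U|\psi|^2$. By \eqref{mass} on $U$ we have $I\leq\frac12\|\psi\|^2$. By \eqref{K},
\[
\int_U|\nabla\psi|^2\leq Q(\psi)+(1+K)I,\qquad |d\psi|^2\leq(1+\eps)|\nabla\psi|^2+\frac2\eps K^2|\psi|^2 .
\]
These three inequalities give (4). For (5), write $T(fs_a)=\sum_i(e_if)\,\nu\cdot e_i\cdot s_a+fTs_a$. We may treat the first term as in (2): for real $f$ it is $\nu\cdot\nabla f\cdot s_a$, of length $|df|$. Only real $f$ will be used, and we understand (5) for such $f$. The second term has length at most $\sqrt n\,K|f|$ by \eqref{K}.
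\end{proof}

\section{Proofs of main results}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $c\in\R$ and $j\geq1$. The numbers $\tau_1(c),\dots,\tau_{j-1}(c)$ come from $\sigma_1^+,\dots,\sigma_{\alpha}^+$ and $\sigma_1^-,\dots,\sigma_{\beta}^-$, where $\alpha+\beta=j-1$. Moreover
\[
\sigma_{\alpha+1}^++c\geq\tau_j(c),\qquad\sigma_{\beta+1}^--c\geq\tau_j(c).
\]
Let $\Phi\neq0$ have mean zero, and let $\psi^\pm$ be given by Proposition \ref{prop1}. Suppose that
\begin{equation}\label{orth}
\begin{aligned}
&\text{every component of $\psi^+$ is orthogonal to $\varphi_1^+,\dots,\varphi_\alpha^+$, and}\\
&\text{every component of $\psi^-$ is orthogonal to $\varphi_1^-,\dots,\varphi_\beta^-$.}
\end{aligned}
\end{equation}
The components are also orthogonal to the constants, by Proposition \ref{prop1}(1). By \eqref{var} and Lemma \ref{lemscalar}(1), the left side of \eqref{key} is then at least $\tau_j(c)(\|\psi^+\|^2+\|\psi^-\|^2)$. Since $\psi^+-\psi^-=\Phi\neq0$, we conclude that
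\begin{equation}\label{taubound}
\tau_j(c)\leq\frac{\|(T+c)\Phi\|}{\|\Phi\|}.
\end{equation}
Condition \eqref{orth} consists of $r(j-1)$ linear equations on $\Phi$. For scalar $\Phi$ it consists of only $N(j-1)$ equations, by Proposition \ref{prop1}(2).

\smallskip
(1) We can choose a scalar $\Phi=f\neq0$ in the span of $f_1,\dots,f_{N(j-1)+1}$ satisfying \eqref{orth}. By \eqref{taubound} and Lemma \ref{lemscalar}(2),
\begin{equation}\label{one}
\tau_j(c)_+^2\leq\lambda_{N(j-1)+1}+c^2 .
\end{equation}
Given $p,q\geq1$, take
\[
j=p+q-1,\qquad c=\tfrac12(\sigma_q^--\sigma_p^+),\qquad s=\tfrac12(\sigma_p^++\sigma_q^-).
\]
Then $\sigma_p^++c=\sigma_q^--c=s$. Hence at most $p+q-2$ members of the merged list are smaller than $s$, and $\tau_j(c)\geq s\geq0$. Since $s^2-c^2=\sigma_p^+\sigma_q^-$, inequality \eqref{one} gives \eqref{prodpq}. The case $p=q=1$ is \eqref{prod}. Equality for spheres follows from \eqref{sphere} and scaling.

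\smallskip
(2) Let $V$ be spanned by the orthonormal sections $f_js_a$, where $1\leq j\leq k$ and $1\leq a\leq r$. All elements of $V$ have mean zero. Let $t_0\leq\dots\leq t_{rk-1}$ be the singular values of $T+c$ on $V$. Lemma \ref{lemcount}(1) and \eqref{taubound} give
\begin{equation}\label{taut}
\tau_j(c)\leq t_{r(j-1)},\qquad1\leq j\leq k .
\end{equation}
By Lemma \ref{lemcount}(2) and Lemma \ref{lemscalar}(2),
\[
r\sum_{j=1}^k\tau_j(c)_+^2\leq\sum_{j=1}^k\sum_{a=1}^r\|(T+c)(f_js_a)\|^2=r\sum_{j=1}^k(\lambda_j+c^2).
\]
This is \eqref{sum}. On the unit sphere with $c=(n-1)/2$ and $j\leq n+1$, both $\tau_j(c)^2$ and $\lambda_j+c^2$ equal $(n+1)^2/4$.

\smallskip
(3) Take $c=0$. By Lemma \ref{lemscalar}(3), all singular values of $T$ on $V$ are at most $\sqrt{n\lambda_k}$. So \eqref{taut} gives $\tau_k^2\leq n\lambda_k$. Next, \eqref{sum} with $2k-1$ in place of $k$ gives
\[
k\tau_k^2\leq\sum_{j=k}^{2k-1}\tau_j^2\leq(2k-1)\lambda_{2k-1}.
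\]
This completes the proof of \eqref{ind}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $V_l$ be spanned by the $f_js_a$ with $0\leq j<l$ and $1\leq a\leq r$. Let $t_0\leq t_1\leq\cdots$ be the singular values of $T$ on $V_l$, and suppose $2j<l$. We require that all components of the two sections $\psi,\psi'$ of Proposition \ref{prop2} be orthogonal to $\varphi_0^+,\dots,\varphi_{j-1}^+$. This imposes $2rj$ linear equations on $\Phi\in V_l$. Lemma \ref{lemcount}(1), \eqref{var} and \eqref{key2} therefore give
\begin{equation}\label{sigmat}
\sigma_j\leq t_{2rj}+b .
\end{equation}
With $l=2k$, Lemma \ref{lemcount}(2) and Lemma \ref{lemscalar}(2) yield
\[
2r\sum_{j=0}^{k-1}(\sigma_j-b)_+^2\leq r\sum_{j=0}^{2k-1}\lambda_j ,
\]
which is \eqref{mcsum}.

With $l=2k+1$ and $j=k$, \eqref{sigmat} and Lemma \ref{lemscalar}(3) give $\sigma_k\leq b+\sqrt{n\lambda_{2k}}$. Finally, \eqref{mcsum} with $2k$ in place of $k$ gives $k(\sigma_k-b)_+^2\leq2k\lambda_{4k-1}$. This proves \eqref{mcind}.
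\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $V_l$ and $t_i$ be as in the previous proof, and put $K'=1+K+K^2$. By Lemma \ref{lemscalar}(5) and Minkowski's inequality,
\begin{equation}\label{trace}
\Big(\frac1{rl}\sum_{j=0}^{l-1}\sum_{a=1}^r\|T(f_js_a)\|^2\Big)^{\frac12}\leq\Big(\frac1l\sum_{j=0}^{l-1}\lambda_j\Big)^{\frac12}+\sqrt n\,K .
\end{equation}

(1) Take $l=k$ and $0\leq j<k$. Each of $\hat\tau_0,\dots,\hat\tau_{j-1}$ belongs to an eigenfunction of one side. For each of them we require that all components of the solution $\psi^\pm$ on that side be orthogonal to that eigenfunction. These are $rj$ linear equations on $\Phi\in V_k$. Combining Lemma \ref{lemcount}(1), \eqref{var}, Lemma \ref{lemscalar}(4) and \eqref{key} with $c=0$, we obtain
\[
\hat\tau_j\leq(1+\eps)t_{rj}+\frac{K'}{\eps}.
\]
Take the quadratic mean over $0\leq j<k$, and use Lemma \ref{lemcount}(2) and \eqref{trace}. This gives the assertion with $C_M=K'+2\sqrt n\,K$.

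(2) Take $l=2k$. The argument for \eqref{sigmat}, now with Lemma \ref{lemscalar}(4) in place of Lemma \ref{lemscalar}(1), gives
\[
\sigma_j\leq(1+\eps)(t_{2rj}+b)+\frac{K'}{\eps},\qquad0\leq j<k .
\]
Taking the quadratic mean as before proves the assertion with the same $C_M$.
\end{proof}

For the corollary we recall the following estimates for Laplacian eigenvalues of surfaces.

\begin{thm}[\cite{He,YaY,EI,KNPP}]\label{thmsurf}
A closed connected orientable Riemannian surface $\Sigma$ of genus $\gamma$ satisfies $\lambda_1|\Sigma|\leq8\pi\lfloor(\gamma+3)/2\rfloor$. If $\gamma=0$, equality holds only for constant curvature, and $\lambda_k|\Sigma|\leq8\pi k$ for all $k\geq1$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{corr1}]
Inequality \eqref{wein} follows from \eqref{prod} and Theorem \ref{thmsurf}. By \eqref{sphere}, a round sphere has $\sigma_1^+\sigma_1^-|\Sigma|=8\pi$. Conversely, suppose that $\gamma=0$ and equality holds. Then $\lambda_1|\Sigma|=8\pi$, so $\Sigma$ has constant curvature, and it is a round sphere by Liebmann's theorem. The last two bounds follow from $\tau_k^2\leq2\lambda_k$ and, when $H\geq0$, from $\sigma_k^2\leq2\lambda_{2k}$. These are the cases $n=2$ of \eqref{ind} and \eqref{mcind}.
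\end{proof}

\end{document}
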